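\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}

\newcommand{\out}{\operatorname{out}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\opt}{\mathsf{OPT}_{\mathsf{LP}}}
\newcommand{\EDP}{\textsf{EDP}}
\newcommand{\EDPwC}{\textsf{EDPwC}}
\newcommand{\ANF}{\textsf{ANF}}
\newcommand{\pset}{\mathcal{P}}
\newcommand{\kset}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbf{E}}

\begin{document}

\title{Tight Bounds for All-or-Nothing Routing in Undirected Graphs\\ with Constant Congestion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

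\begin{abstract}
In the All-or-Nothing Flow problem we are given an undirected graph and a collection of source-sink pairs. We wish to select as many pairs as possible, so that each of them can send a full unit of flow while the edge congestion stays bounded.

For every integer $c\geq 1$ and every $\eps>0$, we give an efficient randomized algorithm with congestion $c+\eps$ and approximation factor $(\log n)^{1/(c+1)}\poly\log\log n$. In particular, congestion $1+\eps$ suffices for a factor $\tilde O(\sqrt{\log n})$. The best previously published factor for $k$ pairs was $O(\log^2 k)$, without congestion. Our exponent is the one in the hardness result of Andrews et al.\ for congestion $c$. For every non-integral congestion bound $\eta>1$, we conclude that the integrality gap of the multicommodity flow relaxation is $(\log n)^{1/\lceil\eta\rceil}$, up to $\poly\log\log n$ factors.
\end{abstract}

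\section{Introduction}

This paper is about the tradeoff between throughput and congestion in undirected networks. The input is a graph $G$ with unit edge capacities and $k$ demand pairs $(s_1,t_1),\ldots,(s_k,t_k)$, and we would like to route many of the pairs. In Edge Disjoint Paths with Congestion (\EDPwC), every routed pair receives a path, and an edge may lie on at most $c$ paths. The case $c=1$ is the Edge Disjoint Paths problem (\EDP). In All-or-Nothing Flow (\ANF), a routed pair must still send a full unit, but it may divide this unit among several paths. Both problems have the same multicommodity flow relaxation, whose value we denote by $\opt$.

For \EDP, this relaxation has integrality gap $\Theta(\sqrt n)$~\cite{CKS06}. The picture changes when some congestion is allowed. Following work of Andrews~\cite{Andrews}, Chuzhoy~\cite{Chuzhoy} obtained an $O(\log^{23.5}k\log\log k)$-approximation with congestion $14$, and Chuzhoy and Li~\cite{ChuzhoyLi} obtained a polylogarithmic approximation with congestion $2$. A polylogarithmic loss is necessary. Andrews et al.~\cite{ACGKTZ} proved that, for all constant integers $c\geq1$ and all $\delta>0$, neither \EDPwC{} nor \ANF{} has a $(\log n)^{(1-\delta)/(c+1)}$-approximation with congestion $c$, unless \textsf{NP} has randomized quasi-polynomial time algorithms. It remains to understand which power of the logarithm is the correct one.

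This question is open even for \ANF. Chekuri, Khanna and Shepherd introduced the problem~\cite{CKS04} and gave an $O(\log^2k)$-approximation without congestion~\cite{CKS05}. Bansal, Jambulapati and Saranurak~\cite{BJS} recently listed this as the best known factor, and asked whether it can be improved to $\log^{1+o(1)}k$. The algorithms above begin by decomposing the entire fractional solution into well-linked pieces, or along a hierarchy of cuts. This step pays the flow-cut gap, which is logarithmic. The lower bounds of~\cite{ACGKTZ}, on the other hand, are at most $\sqrt{\log n}$. We show that for \ANF{} the exponents in these lower bounds are achievable, at the price of an arbitrarily small additional congestion.

\paragraph{Other related results}
Randomized rounding~\cite{RT} gives a constant-factor approximation with congestion $O(\log n/\log\log n)$. See~\cite{CCRRSW} for the version of \ANF{} with arbitrary demands in this regime. Without congestion, \EDP{} is hard to approximate within almost polynomial factors~\cite{CKN}. Improved flow-expander decompositions, which are close relatives of well-linked decompositions, appear in~\cite{BJS,Anand}.

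\paragraph{Our results and techniques}
Throughout, $n$ is the total number of vertices, edges and demand pairs. The following is our main theorem.

\begin{theorem}\label{thm: main}
For every integer $c\geq 1$ and every $0<\eps\leq 1$, there is a randomized polynomial-time algorithm for \ANF{} that w.h.p.\ routes
\[\Omega\left(\frac{\opt}{(\log n)^{1/(c+1)}(\log\log n)^{8}}\right)\]
demand pairs with congestion at most $c+\eps$.
\end{theorem}

The exponent cannot be improved relative to $\opt$, even if the congestion is allowed to be close to $c+1$. To see this we adapt the random construction of~\cite{ACGKTZ} to non-integral congestion.

\begin{theorem}\label{thm: gap}
For every integer $c\geq 1$ and every real $\eta<c+1$, there are arbitrarily large instances in which at most $O\left(\opt\cdot(\log\log n)^3/(\log n)^{1/(c+1)}\right)$ pairs can be routed with congestion $\eta$.
\end{theorem}

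Therefore, for every non-integral $\eta>1$, the integrality gap with congestion $\eta$ is $(\log n)^{1/\lceil\eta\rceil}$ up to $\poly\log\log n$ factors. When no edge has capacity $1$, we do not need to violate the capacities at all.

\begin{corollary}
Let $u\geq2$ be a fixed integer. In graphs whose edge capacities are integers of value at least $u$, \ANF{} has a $(\log n)^{1/u}\poly\log\log n$-approximation without congestion.
\end{corollary}

Indeed, replace an edge of capacity $u_e$ by $\min\{k,\lfloor u_e/u\rfloor\}$ parallel edges. This decreases $\opt$ by a factor of at most $2u$. Now use Theorem~\ref{thm: main} with $c=u-1$ and $\eps=1$.

We point out what we do not prove. Our flows are not integral, so we do not determine the exponent for \EDPwC. We do not remove the additive $\eps$ in unit-capacity graphs, and our bounds depend on $n$ and not only on $k$. Finally, the hardness result of~\cite{ACGKTZ} is stated for integral congestion; for congestion $c+\eps$, the matching lower bound that we prove is the integrality gap.

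The idea of the algorithm is to pay the logarithmic factor on only a small part of the flow. Suppose we sample the flow-paths of the LP solution at rate $p$. An edge then receives more than $c$ paths with probability roughly $p^{c+1}$. The usual alteration method discards every path that contains such an edge, which is too expensive when the paths are long. We keep these paths instead, and only remove the short segments around the overloaded edges. The removed segments define a new set of demands, which we route using the oblivious routing of R\"acke~\cite{Racke}. This loses a factor $O(\log n)$, so the repair causes expected congestion about $p^{c+1}\log n$. The value $p\approx(\log n)^{-1/(c+1)}$ is where this becomes small.

There are two obstacles to turning this expectation into a guarantee for every edge. First, a removed segment carries a whole unit of flow, and this unit has to be spread thinly before it is rerouted. We contract the graph, along the lines of~\cite{Andrews,Chuzhoy}, until a random walk of $\poly\log\log n$ steps from any vertex achieves such spreading. The contracted sets have only polylogarithmic boundary, so we lose a factor of only $\poly\log\log n$. We call these walks \emph{ports}. The ports of a path are counted as part of its load. As a result, a port is available at both ends of every removed segment.

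Second, the overloads are strongly correlated. A single long path may run along a cut and create conflicts with all paths that cross it. We remove such behavior before sampling. We associate the vertices of each path with clusters of a decomposition tree, place sparse random markers on them, and let the path jump between markers of the same cluster. The jumps are so rare that they cause negligible congestion. Afterwards, no path has a noticeable influence on the repair flow of any edge, and a bounded differences inequality completes the analysis.

\section{Preliminaries and Notation}

\paragraph{Problem Definition}
The graph $G=(V,E)$ is undirected and may have parallel edges. A set of demand pairs is \emph{routable with congestion $\eta$} if all its pairs can simultaneously send one flow unit each, with at most $\eta$ flow units on every edge. This can be tested, and the flow found, by linear programming. The relaxation asks for a maximum multicommodity flow of congestion $1$, in which each pair sends at most one unit. Its value is $\opt$.

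We treat $c$ and $\eps$ as constants, and asymptotic notation may depend on them. We assume that some pair is connected, so $\opt\geq1$. We also assume that $n$ exceeds a large constant, since otherwise routing a single pair is enough. Logarithms are to base $2$, and $\Lambda=\log\log n$. An event holds w.h.p.\ if it fails with probability $1/\poly(n)$.

\paragraph{General Notation}
For a vertex set $S$, let $\out(S)$ be the set of edges with exactly one endpoint in $S$. The degree of $v$ is $d(v)$, and $\vol(S)=\sum_{v\in S}d(v)$. A \emph{demand} $D$ assigns non-negative values to pairs of vertices, and $D(S)$ is the total value of the pairs separated by $S$. For distributions $\nu,\nu'$ on vertices, $\nu\times\nu'$ is the demand that asks to send $\nu(a)\nu'(b)$ flow units from $a$ to $b$. Routing it moves one flow unit from $\nu$ to $\nu'$.

\paragraph{Sparsest Cut and the Flow-Cut Gap}
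\begin{theorem}[\cite{LLR,AR}]\label{thm: flow-cut}
Let $q\geq 2$. If a demand $D$ has at most $q$ non-zero pairs, and $D(S)\leq\eta|\out(S)|$ for all $S$, then $D$ can be routed with congestion $O(\eta\log q)$. Given vertex weights $w$, at most $q$ of which are non-zero, we can efficiently find a partition $(A,B)$ that minimizes $|E(A,B)|/\min\{w(A),w(B)\}$ to within a factor $O(\log q)$.
\end{theorem}

\paragraph{Decomposition Trees and Oblivious Routing}
The next two theorems apply to connected graphs of size at most $n$. We use the first only where a polylogarithmic loss is harmless. The second is the source of the factor $\log n$ in Theorem~\ref{thm: main}.

\begin{theorem}[\cite{HHR}]\label{thm: tree}
We can efficiently find a laminar family of vertex sets, called \emph{clusters}, of depth $O(\log n)$ and containing the whole vertex set, with the following property. If $D(S)\leq\eta|\out(S)|$ for every cluster $S$, then $D$ can be routed with congestion $O(\eta\log^2n\log\log n)\leq\eta\log^3n$.
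\end{theorem}

\begin{theorem}[\cite{Racke}]\label{thm: oblivious}
One can fix a unit flow between every pair of vertices, such that any demand routable with congestion $\eta$ causes congestion $O(\eta\log n)$ when routed along these fixed flows.
\end{theorem}

\paragraph{Random Walks}
In one step, a lazy random walk stays in place with probability $1/2$, and otherwise traverses a uniformly random incident edge. All our walks have the same number $T$ of steps. Let $\mu_v$ be the distribution of the last vertex of the walk from $v$, and let $g_v(e)$ be the expected number of times that this walk traverses $e$. Since the degrees form a stationary measure, for all vertices $a$ and edges $e$,
\begin{equation}\label{eq: stationary}
\sum_v d(v)\mu_v(a)=d(a),\qquad \sum_v d(v)g_v(e)=T.
\end{equation}

\paragraph{The Grouping Technique}
We use the grouping of~\cite{CKS04} in the following form; see also~\cite[Theorem 5]{Chuzhoy}.

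\begin{theorem}\label{thm: grouping}
Suppose that items, each of weight at most $\kappa$, are placed on the vertices of a connected graph. We can efficiently partition them into groups of weight at most $3\kappa$, and find edge-disjoint trees, one for each group, containing the locations of its items. If there is more than one group, then each has weight at least $\kappa$.
\end{theorem}

\paragraph{Probabilistic Tools}
Besides the Chernoff bound, we use McDiarmid's inequality~\cite{McD}. If $F$ is a function of independent variables, and changing the $i$th variable changes $F$ by at most $\Delta_i$, then $\Pr[F>\E F+a]\leq\exp(-2a^2/\sum_i\Delta_i^2)$. We also use the following fact, as in~\cite{SSS}.

\begin{observation}\label{obs: symmetric}
If $z_1,\ldots,z_r\in[0,1]$ and $\sum_iz_i\geq c$, then $\sum_{I:|I|=c}\prod_{i\in I}z_i\geq1$.
\end{observation}
\begin{proof}
The expression is concave under shifting value from one variable to another. Among vectors with a given sum, it is therefore minimized by one with at most one fractional entry. Such a vector has at least $c$ entries equal to $1$.
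\end{proof}

\section{The Algorithm}

\subsection{The Starting Point}

We compute an optimal LP solution and decompose it into paths. Let $L=\Theta(\log n)$ be a sufficiently large even integer. For each demand pair we perform $L/2$ independent trials. A trial returns each flow-path of the pair with probability equal to its flow, and returns nothing with the remaining probability. By the Chernoff bound, the resulting multiset $\pset_0$ of paths w.h.p.\ satisfies:
\begin{itemize}
\item $|\pset_0|\geq L\cdot\opt/4$;
\item every edge lies on at most $L$ paths, and every demand pair has at most $L$ paths.
\end{itemize}
Each path has two \emph{ends}, located at its first and last vertices. We give each end weight $1/L$, and let $\pi(A)$ be the total weight of the ends located in $A\subseteq V$. Thus $\pi(V)=2|\pset_0|/L$. The ends keep their weights even if their path is later discarded.

\subsection{Legal Contracted Graph}

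We use the parameters
\[K=\log^{4c+22}n,\qquad \gamma=100\lceil\log(200K^4L)\rceil=\Theta(\Lambda),\qquad T=\lceil8\gamma^2\ln(K^4)\rceil=\Theta(\Lambda^3).\]
We maintain a subgraph $G'$ of $G$, obtained by deleting edges. The \emph{items} of a set $X\subseteq V$ are the ends located in $X$, and the edges of $\out_{G'}(X)$. Such an edge has weight $1$, and is located at its endpoint in $X$. Let $w(X)$ be the total weight of the items of $X$. We say that $X$ is \emph{$\alpha$-well-linked} if, for every partition $(X_1,X_2)$ of $X$, we have $|E_{G'}(X_1,X_2)|\geq\alpha\min\{w_1,w_2\}$, where $w_i$ is the weight of the items of $X$ located in $X_i$.

The next claim is the standard well-linked decomposition~\cite{CKS05,Chuzhoy}.

\begin{claim}\label{claim: decomposition}
There is $\alpha=\Omega(1/\Lambda^2)$ for which the following holds. Any set $A$ with $w(A)\leq K^5$ can be efficiently partitioned into $\alpha$-well-linked sets of weight at most $w(A)$, with at most $w(A)/25$ edges between different sets.
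\end{claim}
\begin{proof}
Let $\alpha_0=1/(c_0\Lambda)$ for a large constant $c_0$, and start from the partition $\{A\}$. Suppose the algorithm of Theorem~\ref{thm: flow-cut} finds a partition $(X_1,X_2)$ of a current set $X$, with $w_1\leq w_2$ and $|E_{G'}(X_1,X_2)|<\alpha_0w_1$. We then replace $X$ by $X_1$ and $X_2$, and charge $\alpha_0$ per unit of weight to the items of $X$ located in $X_1$. Notice that $w(X_1)\leq2w(X)/3$ and $w(X_2)\leq w(X)$.

A set containing an item has weight between $1/L$ and $K^5$, so each item is charged $O(\Lambda)$ times. Each cut edge creates two new items. Hence the number $m'$ of cut edges satisfies $m'\leq O(\alpha_0\Lambda)(w(A)+2m')$, which gives $m'\leq w(A)/25$. Every set has at most $K^5L$ items, so the approximation factor is $O(\Lambda)$, and the final sets are $\Omega(\alpha_0/\Lambda)$-well-linked.
\end{proof}

\begin{definition}
Suppose $V$ is partitioned into sets called \emph{hubs}, each of which is either a single vertex, or an $\alpha$-well-linked set of weight at most $K^5$. The graph $H$ obtained from $G'$ by contracting the hubs, keeping parallel edges and removing loops, is a \emph{legal contracted graph}.
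\end{definition}

Deleting an edge of $H$ from $G'$ only removes items from hubs, so it preserves legality. From now on, degrees, volumes, cuts and random walks refer to $H$.

\begin{definition}
Let $C$ be a connected component of $H$ containing an edge, with a family of clusters given by Theorem~\ref{thm: tree}. A cluster $S\neq C$ is \emph{wide} if $|\out(S)|\geq K$. We say that $C$ is \emph{good} if every cluster $S\neq C$ that is not wide has a \emph{small side} $U\in\{S,C\setminus S\}$, such that $\vol(U)\leq\gamma|\out(S)|$, and $\mu_v(U)\leq1/K$ for all $v\in C$.
\end{definition}

\begin{theorem}\label{thm: contracted}
We can efficiently find a legal contracted graph $H$ in which every component containing an edge is good, while deleting at most $\pi(V)/10$ edges of $G$.
\end{theorem}
\begin{proof}
A cut $(A,C\setminus A)$ of a component $C$ is \emph{violating} if $1\leq|\out(A)|\leq K^4$, and both of its sides have volume greater than $\gamma|\out(A)|$. We first show how to find such cuts. The argument is the local analysis of random walks from~\cite{LS,ST}.

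\begin{claim}\label{claim: violating}
If $\vol(C)\geq8K^4$, then we can efficiently either find a violating cut of $C$, or find clusters for which $C$ is good.
\end{claim}
\begin{proof}
Fix $v\in C$, and let $f_j(a)$ be the probability that the walk from $v$ is at $a$ after $j$ steps, divided by $d(a)$. Denote $\|f\|^2=\sum_ad(a)f(a)^2$ and $\mathcal E(f)=\sum_{(a,b)\in E(H)}(f(a)-f(b))^2$. The eigenvalues of the lazy walk lie in $[0,1]$, so $\|f_{j+1}\|^2\leq\|f_j\|^2-\mathcal E(f_j)/2$.

Suppose $\|f_j\|^2\geq1/K^4$. Let $\sigma=\|f_j\|^2/4$ and $h=\max\{f_j-\sigma,0\}$. Since $\sum_ad(a)f_j(a)=1$, the support of $h$ has volume at most $4K^4\leq\vol(C)/2$, and $\|h\|^2\geq\|f_j\|^2-2\sigma=\|f_j\|^2/2$. If a set $A=\{a\mid h(a)>r\}$ with $r\geq0$ has $\vol(A)>\gamma|\out(A)|$, then it defines a violating cut. Otherwise,
\[\frac{\|h\|^2}{\gamma}\leq\sum_{(a,b)\in E(H)}|h(a)^2-h(b)^2|\leq\sqrt{2\,\mathcal E(h)\,\|h\|^2}.\]
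Then $\mathcal E(f_j)\geq\mathcal E(h)\geq\|f_j\|^2/(4\gamma^2)$, and $\|f_{j+1}\|^2\leq(1-1/(8\gamma^2))\|f_j\|^2$.

Recall that $\|f_0\|^2\leq1$. If no violating cut is found for any $v$ and any $j<T$, then $\|f_T\|^2\leq1/K^4$ for all $v$. By the Cauchy--Schwarz inequality, $\mu_v(U)\leq\sqrt{\vol(U)}/K^2$ for all $v$ and $U$.

Now compute the clusters. Let $S\neq C$ be a cluster that is not wide. If $S$ defines a violating cut, we are done. Otherwise one side $U$ has $\vol(U)\leq\gamma|\out(S)|\leq K^2$, and so $\mu_v(U)\leq1/K$ for all $v$.
\end{proof}

We start with $H=G'=G$. As long as some component $C$ containing an edge is not known to be good, we perform one of the following steps.

\paragraph{Case 1:} $\vol(C)<8K^4$. If $\pi(C)\geq100K^4$, we delete all edges of $H$ in $C$. Otherwise, we repartition the union of the hubs of $C$ using Claim~\ref{claim: decomposition}, and delete all edges between the new hubs. In both situations at most $\pi(C)/25$ edges are deleted, and $C$ is replaced by isolated hubs.

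If $\vol(C)\geq8K^4$, we apply Claim~\ref{claim: violating}. Assume that it returns a violating cut $(A,C\setminus A)$, with $\pi(A)\leq\pi(C\setminus A)$, and let $b=|\out(A)|$.

\paragraph{Case 2:} $\pi(A)<\gamma b$. The union of the hubs of $A$ has weight at most $2\gamma b\leq K^5$. We repartition it using Claim~\ref{claim: decomposition}. The number of edges of $H$ inside $A$ was greater than $(\gamma-1)b/2$, and it is now at most $2\gamma b/25$.

\paragraph{Case 3:} $\pi(A)\geq\gamma b$. We delete the edges of $\out(A)$.

Every step decreases $|E(H)|$, so the procedure terminates. Viewed as subsets of $V$, the components are only refined. In total, Case 1 deletes at most $\pi(V)/25$ edges.

Consider the steps of Case 3 with $\pi(A)\geq100K^4$. Each deletes at most $K^4$ edges. It also decreases the sum $\sum_C\max\{\pi(C)-100K^4,0\}$, which never increases, by at least $100K^4$. These steps therefore delete at most $\pi(V)/100$ edges. In the remaining steps of Case 3, we charge $1/\gamma$ per unit of weight to the ends in $A$. When an end is charged, the weight of its component is at least halved, and it becomes less than $100K^4$. So an end is charged at most $\log(200K^4L)$ times, and these steps also delete at most $\pi(V)/100$ edges.
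\end{proof}

We discard the paths that contain a deleted edge. There are at most $L\pi(V)/10=|\pset_0|/5$ of them. Each remaining path defines a walk in $H$, which we shortcut to a simple path between the same two hubs. Let $\pset$ be the resulting collection. Then $|\pset|\geq L\cdot\opt/5$, and every edge of $H$ lies on at most $L$ paths. A path is \emph{trivial} if it consists of a single hub.

\subsection{Groups and Positions}

Let $\kappa=\Theta(\Lambda^3)$ be sufficiently large. The items of a hub $X$ all lie in one connected component of $G'[X]$. We partition them into groups using Theorem~\ref{thm: grouping}. Every edge of $H$ belongs to two groups, one at each endpoint, and a group contains at most $3\kappa$ edges. We denote by $v_Q$ the hub of a group $Q$.

The groups allow us to forget about the interiors of the hubs. Suppose $F_P$ is an acyclic unit flow in $H$ from the first hub of $P$ to its last hub. For an end $a$, we set $F_P(a)=1$ if $a$ is an end of $P$, and $F_P(a)=0$ otherwise. Define
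\[\load_P(Q)=\min\Big\{1,\sum_{a\in Q}F_P(a)\Big\}.\]

\begin{claim}\label{claim: lifting}
Suppose we are given such flows for a set of paths that belong to distinct demand pairs, and $\sum_P\load_P(Q)\leq c+\eps/2$ for every group $Q$. Then these pairs are routable in $G$ with congestion $c+\eps$.
\end{claim}
\begin{proof}
Let $\lambda=c+\eps/2$. Each edge of $H$ carries at most $\lambda$ flow units, since it belongs to a group. It remains to route the flow inside each hub $X$ that is not a single vertex.

Let $i_P(Q)$ and $o_P(Q)$ be the amounts of $F_P$ that enter and leave $X$ through the items of $Q$. Here the first end of $P$ counts as entering, and the last end as leaving. Since $F_P$ is acyclic, both amounts are at most $\load_P(Q)$. Using the tree of $Q$, we send as much of the entering flow as possible to the leaving items. We distribute the surplus or deficit $i_P(Q)-o_P(Q)$ over the items of $Q$, in proportion to their weights. This is a flow of total value $\max\{i_P(Q),o_P(Q)\}$ in the tree. The trees are edge-disjoint, so these flows cause congestion at most $\lambda$.

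If $X$ has one group, there is no surplus or deficit. Otherwise, we match the surpluses and the deficits of each path arbitrarily. In the resulting demand, an item of weight $w$ has total demand at most $\lambda w/\kappa$. Since $X$ is $\alpha$-well-linked and has at most $K^5L$ items, Theorem~\ref{thm: flow-cut} routes this demand in $G'[X]$ with congestion $O(\lambda\Lambda/(\alpha\kappa))\leq\eps/2$.
\end{proof}

A \emph{position} is a pair $x=(P,v)$, where $v$ is a hub on $P\in\pset$. We write $v_x=v$. The position has two items at $v$: the edge or end through which $P$ enters $v$, and the one through which it leaves. Let $E_x$ be the set of those items of $x$ that are edges. For a group $Q$, define
\[y_x(Q)=\big(\text{number of items of $x$ in $Q$}\big)+\sum_{\text{edges }e\in Q}g_{v_x}(e),\]
where the second term is omitted if $P$ is trivial, and the first is $0$ unless $v_Q=v_x$. We think of $y_x(Q)$ as the part of $Q$ that is reserved for $x$ and for a random walk from $v_x$.

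A hub $v$ has at most $Ld(v)$ positions of non-trivial paths. Let $M=3\kappa(T+1)L=O(\Lambda^6\log n)$. From~(\ref{eq: stationary}),
\begin{equation}\label{eq: y}
\sum_Qy_x(Q)\leq2T+2\ \text{ for every }x,\qquad\sum_xy_x(Q)\leq M\ \text{ for every }Q.
\end{equation}

Next, we define the demands that will replace the edges of the paths. Consider a good component $C$. For $v\in C$, the clusters $S$ with $\mu_v(S)\geq0.9$ form a chain. Let $S(v)$ be the smallest one, and let $\nu_v$ be $\mu_v$ conditioned on $S(v)$, so that $\nu_v\leq\frac{10}9\mu_v$. For an edge $e=(u,v)$, let $S(e)$ be the smallest cluster containing $S(u)\cup S(v)$, and let $D_e=\nu_u\times\nu_v$. Finally, let $\omega_e(f)$ be the flow on the edge $f$ when $D_e$ is routed along the fixed flows of Theorem~\ref{thm: oblivious} for $C$. If $e$ and $f$ lie in different components, then $\omega_e(f)=0$.

\begin{observation}\label{obs: demands}
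For every edge $f$, $\sum_e\omega_e(f)=O(T\log n)$. For every edge $e$ of $C$ and every cluster $R\neq C$, we have $D_e(R)\leq3|\out(R)|/K$, and $D_e(R)=0$ unless $R\subsetneq S(e)$.
\end{observation}
\begin{proof}
For $e=(u,v)$, route $\mu_u\times\mu_v$ along $e$ and two independent walks from $u$ and $v$. By~(\ref{eq: stationary}), doing so for all $e$ causes congestion at most $T+1$. Hence $\sum_eD_e$ is routable with congestion $O(T)$, and Theorem~\ref{thm: oblivious} gives the first assertion. If $R$ is wide, then $D_e(R)\leq1\leq|\out(R)|/K$. Otherwise $D_e(R)\leq\nu_u(U)+\nu_v(U)\leq3/K$, where $U$ is the small side of $R$. Lastly, all pairs of $D_e$ lie in $S(e)$.
\end{proof}

\subsection{Shortcutting the Paths}

The following quantity measures the extent to which a position $x$ competes with the positions that use an edge $e$:
\[a_x(e)=\sum_{x':\,e\in E_{x'}}\ \sum_Qy_x(Q)\,y_{x'}(Q).\]
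If $e\in E_x$, then $a_x(e)\geq1$. From~(\ref{eq: y}),
\begin{equation}\label{eq: a}
\sum_ea_x(e)\leq2(2T+2)M\leq\log^2n.
\end{equation}
For a cluster $S$, let $a_x(S)=\sum_{e:S(e)=S}a_x(e)$.

For each path $P$, we will choose a subsequence $\kset(P)$ of its positions, called the \emph{kept} positions, that includes the first and the last one. A \emph{jump} is a pair $x,x'$ of positions that are consecutive in $\kset(P)$, but not on $P$. Its demand is $\nu_{v_x}\times\nu_{v_{x'}}$. Let $J$ be the sum of the demands of all jumps of all paths in $\pset$.

\begin{theorem}\label{thm: shortcuts}
There is an efficient randomized algorithm that chooses the sequences $\kset(P)$, such that w.h.p.:
\begin{itemize}
\item for every path $P$ and cluster $S$, $\sum_{x\in\kset(P)}a_x(S)=O(\log^8n)$; and
\item the demand $J$ is routable in $H$ with congestion $4/\log n$.
\end{itemize}
\end{theorem}
\begin{proof}
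A trivial path keeps its only position, and satisfies the first assertion by~(\ref{eq: a}). In the rest of the proof, only positions of non-trivial paths are considered.

Let $\rho=1/\log^7n$. For every position $x$ and cluster $S$, independently, we place a \emph{marker} $S$ on $x$ with probability $\rho\,a_x(S)$. We then scan each path, starting from its first position. If the current position shares a marker with a later position of the path, we move to the last position with which it shares a marker. Otherwise we move to the next position. The positions that we visit are the kept ones.

We start with the first assertion. Fix $P$ and $S$, and refer to $a_x(S)$ as the \emph{mass} of $x$. A fixed set of positions of total mass $m$ contains no marker $S$ with probability at most $e^{-\rho m}$.

Condition on all markers other than $S$. Until it reaches a position marked $S$, the scan follows a sequence of positions that is now fixed. So w.h.p.\ it collects mass $O(\log n/\rho)$ before reaching such a position, or before it terminates. From such a position, it moves to the last position of $P$ marked $S$, or beyond it. The positions of $P$ that follow the last marker $S$ also have total mass $O(\log n/\rho)$ w.h.p. At most two kept positions remain to be counted, and each has mass at most $\log^2n$. A union bound over $P$ and $S$ proves the first assertion.

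For the second assertion, fix a good component $C$ and a cluster $R\neq C$. For every cluster $S$ of $C$, we choose one side $U_S$ of the cut defined by $R$:
\begin{itemize}
\item If $R$ is not wide, then $U_S$ is its small side.
\item If $R$ is wide, then $U_S=C\setminus R$ when $S\subseteq R$, and $U_S=R$ otherwise.
\end{itemize}
Any pair separated by $R$ has a vertex in $U_S$. So a jump between positions $x,x'$ with a common marker $S$ contributes at most $\nu_{v_x}(U_S)+\nu_{v_{x'}}(U_S)$ to $J(R)$. Every position takes part in at most two jumps. Therefore $J(R)\leq2Y$, where
\[Y=\sum_{\text{markers $S$ placed on positions $x$ in $C$}}\nu_{v_x}(U_S).\]
This is a sum of independent terms, each of value at most $2|\out(R)|/K$.

\begin{claim}\label{claim: expectation}
$\sum_{x}\sum_ea_x(e)\,\nu_{v_x}(U_{S(e)})\leq|\out(R)|\log^3n$, where $x$ and $e$ range over $C$.
\end{claim}
\begin{proof}
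Suppose that $R$ is not wide, and let $U$ be its small side. By~(\ref{eq: stationary}) and~(\ref{eq: a}), the sum is at most
\[O(TM)\cdot L\sum_vd(v)\mu_v(U)=O(TML)\vol(U)\leq O(TML\gamma)|\out(R)|.\]

Suppose now that $R$ is wide. Let $\tau(v)$ be the probability that the walk from $v$ uses an edge of $\out(R)$. For an edge $e=(u,u')$, let $\tau(e)$ be $\tau(u)+\tau(u')$, plus $1$ if $e\in\out(R)$. From~(\ref{eq: stationary}),
\begin{equation}\label{eq: tau}
\sum_x\tau(v_x)\leq LT|\out(R)|,\qquad\sum_e\tau(e)\leq(T+1)|\out(R)|.
\end{equation}

We claim that if an endpoint of $e=(u,u')$ lies in $U=U_{S(e)}$, then $\tau(e)\geq1/10$. Otherwise both endpoints lie in $U$, and $\mu_u(U),\mu_{u'}(U)>0.9$. If $U=R$, this gives $S(u),S(u')\subseteq R$, and hence $S(e)\subseteq R$, contrary to the choice of $U$. If $U=C\setminus R$, then $S(u)\subseteq S(e)\subseteq R$, so $\mu_u(R)\geq0.9$, which is again a contradiction.

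Let $\sep(v,v')$ be $1$ if $R$ separates $v$ from $v'$, and $0$ otherwise. For positions $x,x'$, an edge $e\in E_{x'}$, and a group $Q$, we obtain
\begin{equation}\label{eq: four terms}
\mu_{v_x}(U_{S(e)})\leq\tau(v_x)+\sep(v_x,v_Q)+\sep(v_{x'},v_Q)+10\tau(e).
\end{equation}
Indeed, the left side is at most $\tau(v_x)$ unless $v_x\in U_{S(e)}$. In the latter case, either one of the two $\sep$ terms is $1$, or $v_{x'}\in U_{S(e)}$.

A walk that visits a hub separated from its first hub must use $\out(R)$. Therefore, for every position $x$,
\begin{equation}\label{eq: sep}
\sum_Qy_x(Q)\sep(v_x,v_Q)\leq2T\tau(v_x).
\end{equation}
We multiply~(\ref{eq: four terms}) by $y_x(Q)y_{x'}(Q)$, and sum over $x$, $x'$, $e\in E_{x'}$ and $Q$. By~(\ref{eq: y}) and~(\ref{eq: sep}), each of the first three terms contributes $O(TM)\sum_x\tau(v_x)$. An edge belongs to $E_{x'}$ for at most $2L$ positions $x'$, so the last term contributes $O(TML)\sum_e\tau(e)$. By~(\ref{eq: tau}), the total is $O(T^2ML)|\out(R)|$.

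In both cases the bound is $\poly(\Lambda)\log^2n\cdot|\out(R)|$, and the claim follows.
\end{proof}

We conclude that $\E Y\leq|\out(R)|/\log^4n$. By the Chernoff bound, $Y\leq2|\out(R)|/\log^4n$, except with probability $\exp(-\Omega(K/\log^4n))$. So w.h.p.\ $J(R)\leq4|\out(R)|/\log^4n$ for all clusters $R$ of all components, and Theorem~\ref{thm: tree} completes the proof.
\end{proof}

We fix sequences $\kset(P)$ with these properties, and denote $a_P(e)=\sum_{x\in\kset(P)}a_x(e)$.

\begin{corollary}\label{cor: influence}
For every path $P$ and edge $f$, $\sum_ea_P(e)\,\omega_e(f)=O(\log^{13}n/K)$.
\end{corollary}
\begin{proof}
Consider the demand $D=\sum_ea_P(e)D_e$, and let $R$ be a cluster. By Observation~\ref{obs: demands}, an edge $e$ contributes to $D(R)$ only if $S(e)$ is one of the $O(\log n)$ clusters that contain $R$. Hence $D(R)\leq O(\log n)\cdot O(\log^8n)\cdot3|\out(R)|/K$. By Theorem~\ref{thm: tree}, $D$ is routable with congestion $O(\log^{12}n/K)$. The sum in the statement is the flow on $f$ in the oblivious routing of $D$, so Theorem~\ref{thm: oblivious} applies.
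\end{proof}

\subsection{Finding the Routing}

We use two more parameters,
\[p=\frac1{\Lambda^8(\log n)^{1/(c+1)}},\qquad\theta=\frac{\eps}{16(c+1)}.\]
There are three steps. We first select the demand pairs. We then describe a flow for them, up to a set of repair demands. Finally, we route the repair demands.

\paragraph{Step 1: Sampling.}
Each path $P\in\pset$ is \emph{selected} independently with probability $p/L$. Let $\xi_P$ be the indicator of this event. For a group $Q$, define
\[y_P(Q)=\sum_{x\in\kset(P)}y_x(Q),\qquad z_P(Q)=\min\{1,\,y_P(Q)/\theta\}.\]
We call $Q$ \emph{overloaded} if $\sum_P\xi_Pz_P(Q)\geq c+1$. A kept position $x$ of a selected path is \emph{bad} if $\sum_{Q\text{ overloaded}}y_x(Q)>0.4$, and \emph{good} otherwise. A selected path is \emph{accepted} if its first and last positions are good, and no other path of the same demand pair is selected. The algorithm returns the demand pairs of the accepted paths.

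For the analysis, let
\[\Pi_{P,Q}=\sum_{I}\ \prod_{P'\in I}\xi_{P'}z_{P'}(Q),\]
where $I$ ranges over the $c$-element subsets of $\pset\setminus\{P\}$. This variable is independent of $\xi_P$. By Observation~\ref{obs: symmetric}, $\Pi_{P,Q}\geq1$ whenever $Q$ is overloaded. So for every $x\in\kset(P)$,
\begin{equation}\label{eq: bad}
x\text{ is bad}\quad\Longrightarrow\quad\frac52\sum_Qy_x(Q)\,\Pi_{P,Q}\geq1.
\end{equation}
From~(\ref{eq: y}), $\sum_Pz_P(Q)\leq M/\theta$. Therefore $\E\,\Pi_{P,Q}\leq q^c$, where
\[q=\frac{pM}{L\theta}=O\left(\frac1{\Lambda^2(\log n)^{1/(c+1)}}\right).\]

\begin{claim}\label{claim: many accepted}
The expected number of accepted paths is at least $p\cdot\opt/10$.
\end{claim}
\begin{proof}
Condition on $P$ being selected. By~(\ref{eq: bad}) and~(\ref{eq: y}), a given kept position of $P$ is bad with probability $O(Tq^c)=o(1)$. Another path of the same pair is selected with probability at most $p=o(1)$. So $P$ is accepted with probability at least $p/(2L)$, while $|\pset|\geq L\cdot\opt/5$.
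\end{proof}

\paragraph{Step 2: Constructing the Flow.}
Let $x$ be a good position of a non-trivial path, and let $v=v_x$. With probability at least $0.6$, the walk from $v$ uses no edge that belongs to an overloaded group. With probability at least $0.9$, it terminates in $S(v)$. We condition the walk on both events, whose intersection has probability at least $1/2$. The resulting unit flow out of $v$ is the \emph{port} of $x$. It sends at most $2g_v(e)$ flow units on each edge $e$, and its terminal distribution $\nu'_x$ satisfies $\nu'_x\leq2\nu_v$.

Consider an accepted path $P$, with kept positions $x_0,\ldots,x_r$ at hubs $v_0,\ldots,v_r$. Both $x_0$ and $x_r$ are good. Let $x_i,x_j$, with $i<j$, be good positions such that all kept positions between them are bad. We send one flow unit from $v_i$ to $v_j$ as follows.
\begin{itemize}
\item If $j=i+1$ and $x_i,x_j$ is not a jump, we use the edge of $P$ between $v_i$ and $v_j$.
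\item Otherwise, we send the unit along the port of $x_i$. We then move it through the distributions $\nu'_{x_i},\nu_{v_{i+1}},\ldots,\nu_{v_{j-1}},\nu'_{x_j}$, using the product demand of each consecutive pair. Lastly, we collect it at $v_j$, using the port of $x_j$ in reverse.
\end{itemize}
The product demands are the \emph{repair demands}. The rest of the flow, including the two ends of $P$, is the \emph{direct flow}.

\begin{claim}\label{claim: direct}
Let $\phi_P(Q)$ be the total direct flow of an accepted path $P$ on the items of $Q$. Then $\sum_P\min\{1,\phi_P(Q)\}\leq c+\eps/4$ for every group $Q$.
\end{claim}
\begin{proof}
The items of a good position do not lie in overloaded groups, and the ports avoid these groups. So an overloaded group receives no direct flow.

Assume that $Q$ is not overloaded. Each port is used at most twice, so $\phi_P(Q)\leq4y_P(Q)$. At most $c$ selected paths have $y_P(Q)\geq\theta$, and each of them contributes at most $1$. The values $y_P(Q)$ of the other selected paths sum to at most $(c+1)\theta$. These paths contribute at most $4(c+1)\theta=\eps/4$.
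\end{proof}

\paragraph{Step 3: Routing the Repair Demands.}
Each repair demand corresponds either to a jump, or to an edge $e\in E_x$ of a bad position $x$. It is at most $4$ times the demand of this jump, or at most $4D_e$, respectively. So the sum of the repair demands is at most $4(J+D^*)$, where
\[D^*=\sum_P\xi_P\sum_{x\in\kset(P)\text{ bad}}\ \sum_{e\in E_x}D_e.\]

\begin{theorem}\label{thm: repair}
With probability at least $1-ne^{-2\log^2n}$, the demand $D^*$ is routable in $H$ with congestion $O(1/\Lambda^4)$.
\end{theorem}
\begin{proof}
We use the oblivious routing. Fix an edge $f$, and define
\[W_{P,Q}=\sum_{x\in\kset(P)}y_x(Q)\sum_{e\in E_x}\omega_e(f),\qquad F=\sum_{P,Q}\xi_P\,W_{P,Q}\,\Pi_{P,Q}.\]
By~(\ref{eq: bad}), the flow on $f$ is at most $5F/2$. An edge belongs to $E_x$ for at most $2L$ positions. So by~(\ref{eq: y}) and Observation~\ref{obs: demands},
\[W:=\sum_{P,Q}W_{P,Q}\leq(2T+2)\cdot2L\sum_e\omega_e(f)=O(T^2L\log n).\]
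Therefore,
\[\E F\leq\frac pL\,q^c\,W=O(pq^cT^2\log n)=O(\Lambda^{-8-2c+6})=O(1/\Lambda^4).\]

We now bound the effect of changing one variable $\xi_{P_0}$. Let $B=M/\theta\leq\log^2n$, so that $\sum_Pz_P(Q)\leq B$ for every $Q$. The variable $\xi_{P_0}$ appears in $F$ either as the leading factor, or inside $\Pi_{P,Q}$ for $P\neq P_0$. Changing it changes $F$ by at most
\[\Delta_{P_0}=B^c\sum_QW_{P_0,Q}+B^{c-1}\sum_Qz_{P_0}(Q)\sum_PW_{P,Q}.\]
Summing over all paths gives $\sum_{P_0}\Delta_{P_0}\leq2B^cW\leq\log^{2c+3}n$.

To bound a single $\Delta_{P_0}$, denote $Z=\sum_ea_{P_0}(e)\omega_e(f)$. Since $a_x(e)\geq1$ for $e\in E_x$, we have $\sum_QW_{P_0,Q}\leq(2T+2)Z$. From the definition of $a_x(e)$,
\[\sum_Qz_{P_0}(Q)\sum_PW_{P,Q}\leq\frac1\theta\sum_{x\in\kset(P_0)}\ \sum_{x'}\ \sum_{e\in E_{x'}}\omega_e(f)\sum_Qy_x(Q)y_{x'}(Q)=\frac Z\theta.\]
Corollary~\ref{cor: influence} now gives $\Delta_{P_0}=O(\log^{2c+14}n/K)$. Consequently,
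\[\sum_{P_0}\Delta_{P_0}^2=O\left(\frac{\log^{4c+17}n}K\right)\leq\frac1{\log^4n}.\]
By McDiarmid's inequality, $F\leq\E F+1/\log n$, except with probability $e^{-2\log^2n}$. The theorem follows by a union bound over the edges $f$.
\end{proof}

We are ready to complete the proof of Theorem~\ref{thm: main}. Assume that the event of Theorem~\ref{thm: repair} holds. Together with Theorem~\ref{thm: shortcuts}, it shows that all repair demands can be routed in $H$ with congestion $O(1/\Lambda^4)$. A group has at most $3\kappa=O(\Lambda^3)$ edges, so this routing places at most $\eps/4$ flow units on the items of any group.

For each accepted path $P$, we add its share of this routing to its direct flow, and cancel flow cycles. This gives an acyclic unit flow $F_P$, and it does not increase the flow on any edge. By Claim~\ref{claim: direct}, $\sum_P\load_P(Q)\leq c+\eps/2$ for every group $Q$. By Claim~\ref{claim: lifting}, the returned pairs are routable in $G$ with congestion $c+\eps$.

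The algorithm tests routability by linear programming, and returns the empty set if the test fails. By Claim~\ref{claim: many accepted} and Theorem~\ref{thm: repair}, its output has expected size $\Omega(p\cdot\opt)$. The size never exceeds $n$, so it is at least half of this expectation with probability $1/\poly(n)$. We repeat Step 1 polynomially many times and keep the best solution. W.h.p.\ it contains
\[\Omega(p\cdot\opt)=\Omega\left(\frac{\opt}{(\log n)^{1/(c+1)}(\log\log n)^8}\right)\]
demand pairs.

\section{The Integrality Gap}

In this section we prove Theorem~\ref{thm: gap}. The construction, and the division of the routed pairs into three types, follow~\cite{ACGKTZ}. We include the proof since we need it for non-integral $\eta$.

Let $N$ be large, $g=\lfloor\log N/(10\log\log N)\rfloor$, and $\ell=\lceil g^{c/(c+1)}\rceil$. The graph has $\ell$ layers, each consisting of $N$ vertex-disjoint \emph{special} edges. There are $N$ demand pairs, each with two new terminals. Every pair independently chooses a uniformly random special edge in every layer. We add $\ell+1$ \emph{private} edges for the pair, joining its source, its $\ell$ special edges in layer order, and its sink into a path. This is the \emph{canonical path} of the pair. Notice that $n=\Theta(N\ell)$. We establish three properties, which hold simultaneously with positive probability.

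\paragraph{The fractional solution.}
Let $h=\lceil\log(20\ell)\rceil$. A given special edge of a pair is chosen by at least $h$ other pairs with probability at most $1/h!\leq1/(20\ell)$. By Markov's inequality, with probability at least $0.9$, at least half of the pairs have no such edge. Each of them can send $1/h$ flow units on its canonical path. Hence $\opt=\Omega(N/\log g)$.

\paragraph{Canonical paths.}
Let $\sigma=c_1(\log\ell/\ell)^{1/c}$ for a large constant $c_1$, and fix a set of $\lceil\sigma N\rceil$ pairs. A given special edge is chosen by more than $c$ of them with probability $\Omega(\sigma^{c+1})$. The loads of the edges within a layer are negatively associated~\cite{DR}, and the layers are independent. So the probability that all loads are at most $c$ is $\exp(-\Omega(\sigma^{c+1}N\ell))=\exp(-\Omega(c_1^c\sigma N\log\ell))$. There are only $\exp(O(\sigma N\log\ell))$ such sets. With probability $1-o(1)$, every set of pairs whose canonical paths cause congestion at most $c$ therefore has size at most $\sigma N$.

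\paragraph{Short non-canonical paths.}
Suppose a pair is connected by a non-canonical simple path with at most $g$ edges. Consider the $j\leq g+1$ pairs consisting of this pair and the owners of the private edges of the path. The union of their canonical paths contains the path, so it is connected and has a cycle. If this union has $s$ special edges, then it has $2j+2s$ vertices and $j(\ell+1)+s$ edges. It follows that $j\ell-s\geq j$. In other words, at least $j$ of the $j\ell$ choices made by these pairs repeat an earlier choice.

For $j$ fixed pairs, this has probability at most $(j^2\ell/N)^j$. The expected number of such sets of pairs is therefore at most $\sum_{j\leq g+1}(j^2\ell)^j\leq\sqrt N$. With probability $1-o(1)$, at most $N^{2/3}$ pairs have a non-canonical path with at most $g$ edges.

\medskip
Now consider any set of pairs routed on simple flow-paths with congestion $\eta<c+1$. Take first the pairs that send more than $\eta/(c+1)$ flow units on their canonical paths. No edge lies on $c+1$ of these paths, so there are at most $\sigma N$ such pairs. Every other pair sends at least $1-\eta/(c+1)=\Omega(1)$ flow units on non-canonical paths. With at most $N^{2/3}$ exceptions, such a pair uses $\Omega(g)$ units of capacity, while the graph has $O(N\ell)$ edges. The number of routed pairs is thus at most
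\[\sigma N+N^{2/3}+O\left(\frac{N\ell}g\right)=O\left(\frac{N\log g}{g^{1/(c+1)}}\right)=O\left(\frac{\opt\cdot(\log\log n)^3}{(\log n)^{1/(c+1)}}\right).\]
This proves Theorem~\ref{thm: gap}.

\begin{thebibliography}{99}

\bibitem{Anand} A.~Anand. Greedy region growing: Improved approximations for cutwidth, pathwidth, flow-expander decomposition, and more. arXiv:2610.17237, 2026.

\bibitem{Andrews} M.~Andrews. Approximation algorithms for the edge-disjoint paths problem via R\"acke decompositions. In \emph{FOCS}, 2010.

\bibitem{ACGKTZ} M.~Andrews, J.~Chuzhoy, V.~Guruswami, S.~Khanna, K.~Talwar, and L.~Zhang. Inapproximability of edge-disjoint paths and low congestion routing on undirected graphs. \emph{Combinatorica}, 30(5), 2010.

\bibitem{AR} Y.~Aumann and Y.~Rabani. An $O(\log k)$ approximate min-cut max-flow theorem and approximation algorithm. \emph{SIAM J. Comput.}, 27(1), 1998.

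\bibitem{BJS} N.~Bansal, A.~Jambulapati, and T.~Saranurak. Expander decomposition with almost optimal overhead. arXiv:2602.15015, 2026.

\bibitem{CCRRSW} A.~Chaturvedi, C.~Chekuri, M.~Liu, A.~W. Richa, M.~Rost, S.~Schmid, and J.~Weber. Improved throughput for all-or-nothing multicommodity flows with arbitrary demands. arXiv:2005.04533, 2020.

\bibitem{CKS04} C.~Chekuri, S.~Khanna, and F.~B. Shepherd. The all-or-nothing multicommodity flow problem. In \emph{STOC}, 2004.

\bibitem{CKS05} C.~Chekuri, S.~Khanna, and F.~B. Shepherd. Multicommodity flow, well-linked terminals, and routing problems. In \emph{STOC}, 2005.

\bibitem{CKS06} C.~Chekuri, S.~Khanna, and F.~B. Shepherd. An $O(\sqrt n)$ approximation and integrality gap for disjoint paths and unsplittable flow. \emph{Theory of Computing}, 2, 2006.

\bibitem{Chuzhoy} J.~Chuzhoy. Routing in undirected graphs with constant congestion. arXiv:1107.2554, 2011.

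\bibitem{CKN} J.~Chuzhoy, D.~H.~K. Kim, and R.~Nimavat. Almost polynomial hardness of node-disjoint paths in grids. In \emph{STOC}, 2018.

\bibitem{ChuzhoyLi} J.~Chuzhoy and S.~Li. A polylogarithmic approximation algorithm for edge-disjoint paths with congestion 2. \emph{J. ACM}, 63(5), 2016.

\bibitem{DR} D.~Dubhashi and D.~Ranjan. Balls and bins: A study in negative dependence. \emph{Random Structures and Algorithms}, 13(2), 1998.

\bibitem{HHR} C.~Harrelson, K.~Hildrum, and S.~Rao. A polynomial-time tree decomposition to minimize congestion. In \emph{SPAA}, 2003.

\bibitem{LLR} N.~Linial, E.~London, and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. \emph{Combinatorica}, 15(2), 1995.

\bibitem{LS} L.~Lov\'asz and M.~Simonovits. Random walks in a convex body and an improved volume algorithm. \emph{Random Structures and Algorithms}, 4(4), 1993.

\bibitem{McD} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, 1989.

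\bibitem{Racke} H.~R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. In \emph{STOC}, 2008.

\bibitem{RT} P.~Raghavan and C.~D. Thompson. Randomized rounding: A technique for provably good algorithms and algorithmic proofs. \emph{Combinatorica}, 7(4), 1987.

\bibitem{SSS} J.~P. Schmidt, A.~Siegel, and A.~Srinivasan. Chernoff--Hoeffding bounds for applications with limited independence. \emph{SIAM J. Discrete Math.}, 8(2), 1995.

\bibitem{ST} D.~A. Spielman and S.-H. Teng. A local clustering algorithm for massive graphs and its application to nearly linear time graph partitioning. \emph{SIAM J. Comput.}, 42(1), 2013.

\end{thebibliography}

\appendix
\section{Table of Parameters}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|p{8.5cm}|}\hline
$\Lambda$&$\log\log n$&Abbreviation\\ \hline
$L$&$\Theta(\log n)$&Bound on the number of paths per edge and per pair\\ \hline
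$K$&$\log^{4c+22}n$&Threshold for wide clusters\\ \hline
$\gamma$&$\Theta(\Lambda)$&Volume-to-boundary ratio in violating cuts\\ \hline
$T$&$\Theta(\Lambda^3)$&Number of steps of a random walk\\ \hline
$\alpha$&$\Omega(1/\Lambda^2)$&Well-linkedness of the hubs\\ \hline
$\kappa$&$\Theta(\Lambda^3)$&Grouping parameter\\ \hline
$M$&$3\kappa(T+1)L$&Bound on the total reservation of a group\\ \hline
$\rho$&$1/\log^7n$&Rate of the markers\\ \hline
$\theta$&$\eps/(16(c+1))$&Reservation at which a path counts fully in a group\\ \hline
$p$&$\Lambda^{-8}(\log n)^{-1/(c+1)}$&Sampling rate\\ \hline
\end{tabular}

\end{document}
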